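\documentclass{amsart}
\usepackage[margin=1.4in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\QZ}{\Q_{\ell}/\Z_{\ell}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\cd}{cd}

\begin{document}

\title{Gersten's conjecture for arithmetic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the degrees in which Gersten injectivity holds for the local rings of regular arithmetic surfaces, with no restriction on the singularities of the fibres. The map $K_n(A)\to K_n(\Frac A)$ is injective, integrally, for every even $n$. For every odd $n\geq 3$ it can fail to be injective, in every residue characteristic. Its kernel is always torsion, so the full Gersten conjecture holds for these rings with rational coefficients. For surfaces over $\Z_p$ it holds as soon as $p$ is inverted.
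\end{abstract}

\maketitle

\section{Motivation}\label{sec_motivation}

Let $\mathcal{O}$ be the local ring of a number field $E$ at a finite place, with residue field $\F$. Gersten \cite{Ge} showed that
\[
0\longrightarrow K_n(\mathcal{O})\longrightarrow K_n(E)\longrightarrow K_{n-1}(\F)\longrightarrow 0
\]
is exact for all $n$. For $n=1$ this is the valuation sequence, on which the description of units and ideal classes by id\`eles rests. Now go up one dimension, and let $A$ be the local ring of a regular surface at a closed point $x$, with field of fractions $F$. The sequence turns into the \emph{Gersten complex}
\begin{equation}\label{eq_gersten}
0\longrightarrow K_n(A)\longrightarrow K_n(F)\longrightarrow \bigoplus\nolimits_{y}K_{n-1}(\kappa(y))\longrightarrow K_{n-2}(\kappa(x))\longrightarrow 0,
\end{equation}
where $y$ runs through the curves passing through $x$. Gersten's conjecture asserts that it is exact. Over a field this is a theorem of Quillen \cite{Qu}, and exactness of this kind is what makes Braunling's two-dimensional id\`eles \cite{Br} a resolution.

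For an \emph{arithmetic} surface, the singular points of the fibres give ramified local rings, to which Quillen's method does not apply. Indeed, the conjecture was recently refuted at such points of two surfaces over $\Z_5$, in degrees $3$ and $5$ \cite{OA3}, \cite{OA5}. Both papers leave open whether the offending classes have finite order. This raises two questions:
\begin{enumerate}
\item In which degrees does injectivity survive on arithmetic surfaces?
\item How serious is the failure in the other degrees?
\end{enumerate}

Let $\Lambda$ be one of $\Z$, $\Z_p$, or the henselization $\Z_p^h$ of $\Z_{(p)}$. An \emph{arithmetic surface} is an integral regular scheme $X$, flat and of finite type over $\Lambda$, whose generic fibre is a curve. This covers all regular models of curves over number fields and $p$-adic fields. The closed fibres may be singular and non-reduced. Put
\[
D_n(A):=\ker\bigl(K_n(A)\longrightarrow K_n(\Frac A)\bigr).
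\]
We prove:

\begin{theorem}[Main Theorem]\label{thm_main}
Let $A$ be the local ring of an arithmetic surface at a closed point of residue characteristic $p>0$, or the henselization of such a ring.
\begin{enumerate}
\item $D_n(A)=0$ for every even $n$.
\item $D_n(A)$ is a torsion group for every $n$. The complex \eqref{eq_gersten} is exact after tensoring with $\Q$.
\item If $\Lambda\neq\Z$, or if $A$ is henselian, then $D_n(A)$ is $p$-primary. The complex \eqref{eq_gersten} is then exact after tensoring with $\Z[1/p]$.
\end{enumerate}
\end{theorem}

Trivially $D_1(A)=0$ as well. No further degree can be added, and $p$ has to be inverted:

\begin{theorem}\label{thm_odd}
For every prime $p$ there is an arithmetic surface over $\Z$ with a closed point of residue field $\F_p$ whose local ring $A$ has $D_n(A)\neq 0$ for all odd $n\geq 3$. This remains true after base change to $\Z_p$ and after henselization.
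\end{theorem}

So the answer to the first question is: exactly for $n$ even and $n=1$. Moreover, by Thm. \ref{thm_main}(3) the order of each class in \cite{OA3} and \cite{OA5} is a power of $5$.

The proof of the Main Theorem treats the vertical and the horizontal curves through $x$ separately. Classes on vertical curves are built from $K_0$, $K_1$ and constants, and they never contribute (\S\ref{sec_special}). Classes on a horizontal curve are controlled by the class group of a singular base change of $A$, which is torsion because the residue field is finite. In even degrees a weight argument removes the remaining torsion (\S\ref{sec_generic}).\medskip

\noindent\textit{An application:} Let $\mathcal{K}_n$ be the Zariski $K$-theory sheaf. Write $A^i(X,K_n)$ for the cohomology of the cycle complex
\[
K_n(F)\longrightarrow\bigoplus\nolimits_{y\in X^{(1)}}K_{n-1}(\kappa(y))\longrightarrow\bigoplus\nolimits_{x\in X^{(2)}}K_{n-2}(\kappa(x)).
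\]

\begin{corollary}\label{cor_global}
Let $X$ be an arithmetic surface. After tensoring with $\Q$, the sheafified cycle complex is a flasque resolution of $\mathcal{K}_n\otimes\Q$. Integrally, the following holds.
\begin{enumerate}
\item For $n$ odd, $H^i(X,\mathcal{K}_n)\cong A^i(X,K_n)$ for $i=1,2$.
\item For $n$ even, $H^0(X,\mathcal{K}_n)\cong A^0(X,K_n)$, and there is an exact sequence
\begin{multline*}
0\to H^1(X,\mathcal{K}_n)\to A^1(X,K_n)\to\bigoplus\nolimits_{x\in X^{(2)}}D_{n-1}(\mathcal{O}_x)\\
\to H^2(X,\mathcal{K}_n)\to A^2(X,K_n)\to 0.
\end{multline*}
\end{enumerate}
\end{corollary}

Some questions stay open. We do not show that $D_n(A)$ is finite. For $\Lambda=\Z$ and $n$ odd, we exclude prime-to-$p$ torsion only after henselization. We also say nothing about completed local rings, or about Gersten's conjecture for general discrete valuation rings.\medskip

\textit{History:} Quillen \cite{Qu} and Panin \cite{Pa} settled the conjecture in equal characteristic. Gillet and Levine \cite{GiL} reduced the case of schemes \emph{smooth} over a discrete valuation ring to the case of discrete valuation rings. For ramified rings, injectivity was known in degree two, by van der Kallen \cite{vdK} in dimension two and by Li \cite{Li} in general. I know of no earlier result in a degree $n\geq 3$ which covers all regular arithmetic surfaces. Feld \cite{Fe} found that injectivity fails for $K_2(-;\Z/3)$ on a ramified complete ring of dimension two. Thus one should not expect to deduce Thm. \ref{thm_main}(1) from its analogue with finite coefficients. The integral counterexamples \cite{OA3}, \cite{OA5} came next. Thm. \ref{thm_odd} is modelled on them: for $p=5$ our surface is, up to signs, the quintic of \cite{OA3}, and a cyclotomic class is used in \cite{OA5}. Its novelty lies only in reaching all odd degrees $n\geq 3$ uniformly. The principal contribution of this paper is Thm. \ref{thm_main}.

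\section{The Gersten complex}\label{sec_complex}

\begin{notation}
Until the end of \S\ref{sec_generic}, $A=\mathcal{O}_{X,x}$ for a closed point $x$ of residue characteristic $p$ on an arithmetic surface $X$. We put
\[
k:=\Frac\Lambda,\qquad F:=\Frac A,\qquad R:=A[1/p],\qquad Y:=\Spec A/pA.
\]
Thus $R$ is a principal ideal domain, and it is a localization of the coordinate ring of a smooth affine curve over $k$. We write $K'_n$ for the $K$-theory of coherent sheaves, $\cor$ for finite pushforwards, and $M\{\ell\}$ for the $\ell$-primary torsion of $M$. A \emph{$p$-adic field} is a finite extension of $\Q_p$ or of $\Frac\Z_p^h$. In the second case it has the same absolute Galois group as its completion.
\end{notation}

\subsection{Localization}

\begin{lemma}\label{lem_cohomology}
The complex \eqref{eq_gersten} has cohomology $D_n(A)$ at $K_n(A)$, has cohomology $D_{n-1}(A)$ at the sum over $y$, and is exact elsewhere. The same holds for the henselization of $A$.
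\end{lemma}

\begin{proof}
Let $\mathcal{T}$ be the category of finitely generated torsion $A$-modules, and let $t$ be a regular parameter. The map $K_*(\kappa(x))\to K_*(\mathcal{T})$ factors through the pushforward to $K_*(A/t)$. That pushforward is zero by Gersten's theorem on discrete valuation rings with finite residue field \cite{Ge}. Hence
\[
0\to K_{n-1}(\mathcal{T})\to\bigoplus\nolimits_yK_{n-1}(\kappa(y))\to K_{n-2}(\kappa(x))\to 0
\]
is exact. Splice it with the localization sequence
\[
K_n(A)\to K_n(F)\to K_{n-1}(\mathcal{T})\to D_{n-1}(A)\to 0.\qedhere
\]
\end{proof}

\subsection{Descent and rigidity}

We use the Quillen--Lichtenbaum theorem in the following form; see \cite[Thms. 1.1--1.3]{CM}, and \cite[\S 5]{DF} for products.

\begin{proposition}\label{prop_descent}
Let $Z$ be the spectrum of a field, or a smooth curve over a field, of characteristic $\neq\ell$. Suppose that its residue fields have virtual $\ell$-cohomological dimension at most $3$. In degrees $\geq 2$, the groups $K_*(Z;\Z/\ell^\nu)$ agree with periodic \'etale $K$-theory. The latter is an \'etale sheaf of spectra which is the limit of its Postnikov tower, with homotopy sheaves $\Z/\ell^\nu(j)$ in degree $2j$ and zero in odd degrees. In particular, there is a natural spectral sequence
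\begin{equation}\label{eq_ss}
H^s(Z,\Z/\ell^\nu(j))\Longrightarrow K_{2j-s}(Z;\Z/\ell^\nu)\qquad(2j-s\geq 2).
\end{equation}
Multiplication by a unit acts on it as cup product with the Kummer class.
\end{proposition}

If $\cd_\ell Z$ is finite, we may pass to the colimit and use $\QZ$-coefficients.

\begin{lemma}\label{lem_rigid}
Let $W$ be a henselian discrete valuation ring with finite residue field $\F$ of characteristic $p$. Then $K_m(W)\to K_m(\F)$ is surjective, and $K_m(W)/e\to K_m(\F)/e$ is injective for all $e$ prime to $p$.
\end{lemma}

\begin{proof}
By rigidity \cite{Ga}, $K_*(W;\Z/e)\cong K_*(\F;\Z/e)$. This gives the injectivity. For $m\geq 1$ the group $K_m(\F)$ is finite of some order $e$ prime to $p$. It is therefore the image of $K_{m+1}(\F;\Z/e)$ under the Bockstein map, and this gives the surjectivity.
\end{proof}

\section{The special fibre}\label{sec_special}

For a finite field $\F$ of characteristic $p$, write $Y_\F:=Y\otimes_{\F_p}\F$. We call a class in $K'_n(Y)$ \emph{elementary} if it has the shape
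\[
\cor_{Y_\F/Y}(\gamma\cdot t)\qquad\text{with}\quad\gamma\in K'_j(Y_\F),\quad j\in\{0,1\},\quad t\in K_{n-j}(\F).
\]

\begin{lemma}\label{lem_elementary}
The elementary classes generate $K'_n(Y)$.
\end{lemma}

\begin{proof}
For $n\leq 1$ take $t=1$. Let $n\geq 2$, and consider
\begin{equation}\label{eq_locY}
K_n(\kappa(x))\to K'_n(Y)\to\bigoplus\nolimits_yK_n(\kappa(y))\to K_{n-1}(\kappa(x)),
\end{equation}
where $y$ runs through the generic points of $Y$. Each $\kappa=\kappa(y)$ is a global function field. By results of Harder and Geisser--Levine, $K_m(\kappa)$ is prime-to-$p$ torsion for $m\geq 2$, and for odd $m\geq 3$ it equals $K_m$ of the field of constants \cite[\S VI.6]{We}.

Suppose $n$ is odd. Let $z$ be any point of $Y$, and let $\F$ be the field of constants of $\kappa(z)$. The inclusion $\F\subseteq\kappa(z)$ defines a point $z'$ of $Y_\F$ with residue field $\kappa(z)$. Let $\gamma$ be the class of the structure sheaf of its closure. For generic $z$, the elementary classes built from $\gamma$ map onto the summand $K_n(\kappa(z))$ in \eqref{eq_locY}. For $z=x$ they give the image of $K_n(\kappa(x))$. This proves the claim.

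Now let $n=2i$. Put $N:=K_{n-1}(\overline{\F}_p)\cong\bigoplus_{\ell\neq p}\QZ(i)$. The Frobenius $\varphi$ acts on $N$ by $p^i$, and $K_{n-1}(\F_{p^d})$ is the subgroup killed by $p^{id}-1$. Let $\kappa_\infty:=\kappa\otimes_{\F_p}\overline{\F}_p$, a finite product of fields. For both $\kappa$ and $\kappa_\infty$, Prop. \ref{prop_descent} gives
\[
K_n(-)\{\ell\}\cong K_{n+1}(-;\QZ)\cong H^1(-,\QZ(i+1)).
\]
The group $H^1(\F,\QZ(i+1))$ vanishes for finite $\F$, so $K_n(\kappa)\to K_n(\kappa_\infty)$ is injective. By Kummer theory, the product $\kappa_\infty^\times\otimes N\to K_n(\kappa_\infty)$ is bijective.

For $\F\subseteq\overline{\F}_p$, let
\[
L_\F:=\ker\Bigl(\bigoplus\nolimits_{y'}\kappa(y')^\times\longrightarrow\bigoplus\nolimits_{x'}\Z\Bigr),
\]
with sums over the generic and the closed points of $Y_\F$. It is a quotient of $K'_1(Y_\F)$. Over $\overline{\F}_p$ the displayed map is onto, by weak approximation on the normalization, and hence split. So \eqref{eq_locY} over $\overline{\F}_p$ yields
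\[
K'_n(Y_{\overline{\F}_p})=L_{\overline{\F}_p}\otimes N=\varinjlim\nolimits_{\F}L_\F\otimes N.
\]
Since $K_n(\kappa(x))=0$, the group $K'_n(Y)$ injects into this one.

Given $\alpha\in K'_n(Y)$, choose $\F=\F_{p^d}$ so large that its image comes from a $\varphi$-invariant element $\alpha'$ of the divisible group $M:=L_\F\otimes N$. On $M$ the operator $\varphi^d-1$ is multiplication by $p^{id}-1$, which is surjective. Hence its factor $\sigma:=1+\varphi+\dots+\varphi^{d-1}$ is surjective too. Write $\alpha'=\sigma\beta$. Then
\[
(p^{id}-1)\beta=(\varphi-1)\alpha'=0.
\]
Now $M=(L_\F/\text{torsion})\otimes N$, and torsion-free groups are flat. It follows that $\beta=\sum\gamma_r\otimes t_r$ with $t_r\in K_{n-1}(\F)$. Lift each $\gamma_r$ to $K'_1(Y_\F)$. Then $\sum\cor(\gamma_r\cdot t_r)$ pulls back to $\sigma\beta$ over $\overline{\F}_p$, so it equals $\alpha$.
\end{proof}

\begin{proposition}\label{prop_vertical}
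The map $K_n(A)\to K_n(R)$ is injective for all $n$.
\end{proposition}

\begin{proof}
Its kernel is the image of $K'_n(Y)$. So we must show that an elementary class $\cor(\gamma\cdot t)$, with $t\in K_m(\F)$, vanishes in $K_n(A)$.

We first find a finite flat $\Lambda_{(p)}$-algebra $V$, a maximal ideal $\mathfrak{p}$ with residue field $\F$ at which $V$ is \'etale, and a lift $\tilde t\in K_m(V)$ of $t$. If $\Lambda\neq\Z$, take the unramified extension and apply Lemma \ref{lem_rigid}. Let $\Lambda=\Z$. The unramified extension of $\Z_p^h$ with residue field $\F$ is a filtered union of local rings $V_{\mathfrak{p}}$ as above, with $V$ the integral closure of $\Z_{(p)}$ in a number field. So $t$ lifts to some $K_m(V_{\mathfrak{p}})$. For odd $m\geq 3$ the lift extends to $V$, because $K_{m-1}$ of a finite field is zero. For $m=1$ use the Chinese remainder theorem instead. For even $m$ there is nothing to do.

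Put $B:=A\otimes_{\Lambda_{(p)}}V$. This is a semi-local ring, finite flat over $A$, and $Y_\F=\Spec B/\mathfrak{p}B$. At the points of $Y_\F$ the ring $B$ is \'etale over $A$, hence regular. Thus coherent sheaves on $Y_\F$ have finite projective dimension over $B$, and $\gamma$ defines a class in $K_j(B)$ which dies in $K_j(B[1/p])$. Since $B$ is semi-local, $K_0(B)=H^0(\Spec B,\Z)$ and $K_1(B)=B^\times$. Both inject into the corresponding groups of $B[1/p]$. So the pushforward of $\gamma$ to $B$ is zero. By the projection formula, so is the pushforward of $\gamma\cdot t=\gamma\cdot\tilde t$. Now push forward to $A$.
\end{proof}

\begin{remark}\label{rmk_dvr}
Gersten's conjecture holds at all points of $X$ of codimension at most one. On the generic fibre this is Quillen's theorem. Let $y$ be a generic point of a closed fibre. A class in $K_n(\kappa(y))$ extends to $K'_n(Y)$ for a sufficiently general closed point $x\in\overline{\{y\}}$. By Prop. \ref{prop_vertical}, its pushforward vanishes in $K_n(\mathcal{O}_x)$, and hence in $K_n(\mathcal{O}_y)$.
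\end{remark}

\section{The generic fibre}\label{sec_generic}

For a closed point $y$ of $\Spec R$, let $\tau_y\colon K_n(\kappa(y))\to K_n(R)$ be the pushforward. Localization and Prop. \ref{prop_vertical} give
\begin{equation}\label{eq_bound}
D_n(A)\hookrightarrow\sum\nolimits_y\operatorname{im}\tau_y\subseteq K_n(R).
\end{equation}
Put $E:=\kappa(y)$, a number field or $p$-adic field, and $R_E:=R\otimes_kE$. Let $y'$ be the tautological $E$-point of $\Spec R_E$. Its class $[y']$ lies in the subgroup $\Pic R_E$ of $K_0(R_E)$. The projection formula reads
\begin{equation}\label{eq_projection}
\tau_y(\xi)=\cor_{R_E/R}([y']\cdot\xi)\qquad\text{for }\xi\in K_n(E).
\end{equation}

\subsection{Class groups}

Although $\Pic R=0$, the group $\Pic R_E$ need not vanish, since ramified base change destroys the regularity of $A$. What remains true is classical (compare \cite{MB}). We include the argument.

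\begin{lemma}\label{lem_pic}
For every finite extension $E/k$, the group $\Pic R_E$ is torsion.
\end{lemma}

\begin{proof}
Let $B$ be the normalization of $A$ in one of the factors of $F\otimes_kE$. It is semi-local, normal and excellent, with finite residue fields, and $B[1/p]$ is the corresponding factor of $R_E$. It suffices to show that every Weil divisor on $\Spec B$ has a principal multiple.

Take a resolution $Z\to\Spec B$ \cite{Lip} with one-dimensional fibre over every closed point. The intersection matrix of the exceptional curves is negative definite. So there is an effective divisor $H$, supported on the whole exceptional locus, with $-H$ relatively ample. For the same reason, a positive multiple of the given divisor is the pushforward of a divisor on $Z$ whose line bundle $\mathcal{L}$ has degree zero on all exceptional curves.

Choose $r\geq 1$ such that $H^1(H,\mathcal{O}_H(-sH))=0$ for $s\geq r$. The scheme $rH$ is a proper curve over a finite ring, so its line bundles of multidegree zero form a finite group. Replacing $\mathcal{L}$ by a power, we may assume that it is trivial on $rH$. By the choice of $r$, a trivializing section lifts successively to every $sH$. The theorem on formal functions then gives a global section of $\mathcal{L}$ without zeros on $H$. As $H$ contains all closed points of $Z$, the bundle $\mathcal{L}$ is trivial.
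\end{proof}

\begin{proposition}\label{prop_torsion}
Each $\tau_y$ is killed by a positive integer. If $\Lambda\neq\Z$ and $n\geq 3$ is odd, it is killed by a power of $p$.
\end{proposition}

\begin{proof}
By \eqref{eq_projection} and Lemma \ref{lem_pic}, $\tau_y$ is killed by the order $m$ of $[y']$.

For the second claim, write $m=p^ae$ with $e$ prime to $p$. Let $E_0$ be the maximal unramified subextension of $E/k$, with ring of integers $W$. Since $n-1$ is even and positive, $K_n(\mathcal{O}_E)\to K_n(E)$ is onto. Apply Lemma \ref{lem_rigid} to $W$ and to $\mathcal{O}_E$, which have the same residue field. It shows that every $\xi\in K_n(E)$ is of the form $\xi_0+e\xi'$, with $\xi_0$ coming from $K_n(E_0)$.

The ring $R_{E_0}$ is a localization of the regular semi-local ring $A\otimes_\Lambda W$, so $\Pic R_{E_0}=0$. Therefore
\[
\tau_y(\xi_0)=\cor_{R_{E_0}/R}\bigl(\cor_{R_E/R_{E_0}}[y']\cdot\xi_0\bigr)=0,
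\]
and $p^a\tau_y(\xi)=m\,\tau_y(\xi')=0$.
\end{proof}

\subsection{Even degrees}

In this subsection $\ell$ is any prime, possibly $p$. Let $k'$ be a $p$-adic field or a number field. If $\ell=2$, we assume that $k'$ has no real place. Then $\cd_\ell k'=2$.

\begin{lemma}\label{lem_H2}
Let $j\geq 2$. Let $M$ be either $J(\overline{k'})\{\ell\}(j)$ for a Jacobian $J$ over $k'$, or $P\otimes\QZ(j)$ for a lattice $P$ with finite Galois action. Then $H^2(k',M)=0$.
\end{lemma}

\begin{proof}
First let $k'$ be a non-archimedean local field of characteristic zero, with $q$ elements in its residue field. By local duality, $H^2(k',M)$ is dual to the Galois invariants of $T_\ell J(-j)$, respectively of $P^\vee\otimes\Z_\ell(1-j)$. The latter module has no invariants, since the cyclotomic character has infinite order. An invariant of the former gives a subrepresentation $\Q_\ell(j)\subseteq V_\ell J$. If $\ell\mid q$, this is impossible because $V_\ell J$ is Hodge--Tate with weights $0$ and $1$ \cite{Fo}. If $\ell\nmid q$, the inertia invariants of $V_\ell J$ are the rational Tate module of the special fibre of the N\'eron model. The Frobenius eigenvalues there have absolute value $q^{1/2}$ or $q$, and not $q^j$.

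Now let $k'$ be a number field. Jannsen's Hasse principle \cite[Thm. 1.5]{Ja} says that
\[
H^2(k',M)\longrightarrow\bigoplus\nolimits_vH^2(k'_v,M)
\]
is bijective for every Galois module $M\cong(\QZ)^r$ which is mixed of weights $\neq-2$. Our modules have weight $-1-2j$ and $-2j$ respectively. The archimedean terms vanish by the assumption on $k'$, and the other terms vanish by the first part.
\end{proof}

\begin{proposition}\label{prop_curve}
Let $U$ be a smooth connected affine curve over $k'$, let $y\in U$ be a closed point, and let $n\geq 2$ be even. Then the pushforward $K_n(\kappa(y))\{\ell\}\to K_n(U)$ is zero.
\end{proposition}

\begin{proof}
Write $n=2j-2$, so that $j\geq 2$. After replacing $k'$ by the field of constants, we may assume that $U$ is geometrically connected. Let $J$ be the Jacobian of its smooth compactification, and let $P$ be the lattice of geometric divisors of degree zero supported at infinity. Kummer theory gives
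\[
0\to J(\overline{k'})\{\ell\}(j)\to H^1(U_{\overline{k'}},\QZ(j+1))\to P\otimes\QZ(j)\to 0.
\]
Since $\cd_\ell U_{\overline{k'}}\leq 1$ and $\cd_\ell k'=2$, we have $\cd_\ell U\leq 3$. By Lemma \ref{lem_H2},
\[
H^3(U,\QZ(j+1))=H^2\bigl(k',H^1(U_{\overline{k'}},\QZ(j+1))\bigr)=0.
\]
So only the term $s=1$ of \eqref{eq_ss} contributes in degree $n+1$. This gives a natural injection
\[
K_{n+1}(U;\QZ)\hookrightarrow H^1(U,\QZ(j)).
\]
On a normal connected scheme, $H^1$ with locally constant coefficients injects into $H^1$ of the generic point. Hence $K_{n+1}(U;\QZ)$ injects into the corresponding group of the function field. By localization, the pushforward
\[
K_{n+1}(\kappa(y);\QZ)\longrightarrow K_{n+1}(U;\QZ)
\]
is zero. The Bockstein map commutes with pushforward and maps the left-hand side onto $K_n(\kappa(y))\{\ell\}$. The claim follows.
\end{proof}

\begin{proposition}\label{prop_even}
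For even $n\geq 2$, we have $\tau_y=0$ for all closed points $y$ of $\Spec R$.
\end{proposition}

\begin{proof}
Let $E=\kappa(y)$. We claim that $K_n(E)\otimes\Q/\Z=0$. For a number field, $K_n(E)$ is torsion by Borel's theorem \cite{Bo}. For a $p$-adic field, the divisible group $K_n(E)\otimes\QZ$ embeds into $K_n(E;\QZ)$, which is finite by \eqref{eq_ss} and Lemma \ref{lem_H2}.

Thus $K_n(E)$ is divisible modulo torsion. As $\tau_y$ is killed by an integer (Prop. \ref{prop_torsion}), it suffices to show that $\tau_y(\eta)=0$ for $\eta\in K_n(E)\{\ell\}$. Unless $\ell=2$ and $\Lambda=\Z$, this is Prop. \ref{prop_curve}, applied to the generic fibre $U$ of an affine neighbourhood of $x$.

Let $\ell=2$ and $\Lambda=\Z$. Each real embedding of $E$ sends $\eta$ to a torsion element of $\pi_nKO$. Such an element is zero unless $n\equiv 2\bmod 8$. In that case $\pi_nKO=\Z/2$. Let $\mu\in K_{n-1}(\Z)$ be the image of Adams' element of order two in the stable stem $\pi_{n-1}^s$, which maps to the generator of $\pi_{n-1}KO$ \cite[Thm. 1.2]{Ad}. For $u\in E^\times$, the image of $u\cdot\mu$ in $\pi_nKO$ is non-zero exactly at the real places where $u$ is negative.

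Every pattern of signs is attained by the image of a unit of $A$. Indeed, choose $a\in A$ whose image in $E$ has the required signs. This is possible because $A[1/p]\to E$ is onto. Then take $u=1+p^ra$ with $r$ large. For such a unit we have $\tau_y(u\cdot\mu)=[y]\cdot u\cdot\mu=0$, since $[y]=0$ in $K_0(R)$.

Subtracting $u\cdot\mu$ if necessary, we may assume that $\eta$ maps to zero in $\pi_nKO$ at all real places. By Prop. \ref{prop_real} below, $\eta$ is then the corestriction of a $2$-primary class on $E\otimes_\Q\Q(\sqrt{-1})$. By Prop. \ref{prop_curve}, that class pushes forward to zero on $U\otimes_\Q\Q(\sqrt{-1})$. Hence $\tau_y(\eta)=0$.
\end{proof}

\subsection{Proof of the Main Theorem}

The groups $D_0(A)$ and $D_1(A)$ vanish, because $K_0(A)=\Z$ and $K_1(A)=A^\times$. For $A=\mathcal{O}_{X,x}$ and $n\geq 2$, the assertions on $D_n(A)$ follow from \eqref{eq_bound}, Prop. \ref{prop_torsion} and Prop. \ref{prop_even}.

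The henselization of $A$ is a filtered colimit of local rings of arithmetic surfaces over $\Z_p^h$ or over $\Z_p$. These are the \'etale neighbourhoods of $x$, taken after base change to $\Z_p^h$ if $\Lambda=\Z$. The transition maps are injective, and $D_n$ commutes with such colimits. This settles the henselian case. The assertions on the complex \eqref{eq_gersten} now follow from Lemma \ref{lem_cohomology}. \qed

\begin{proof}[Proof of Cor. \ref{cor_global}]
Let $\mathcal{C}^\bullet$ be the sheafified cycle complex, whose terms are flasque. By Rmk. \ref{rmk_dvr}, the augmented complex $\mathcal{K}_n\to\mathcal{C}^\bullet$ is exact at all points of codimension at most one. Its cohomology sheaves are therefore direct sums of skyscraper sheaves, and have no higher cohomology. Write $\mathcal{D}_n$ for the sum of the skyscrapers $D_n(\mathcal{O}_x)$. Lemma \ref{lem_cohomology} gives
\[
\mathcal{H}^0(\mathcal{C}^\bullet)=\mathcal{K}_n/\mathcal{D}_n,\qquad\mathcal{H}^1(\mathcal{C}^\bullet)=\mathcal{D}_{n-1},\qquad\mathcal{H}^2(\mathcal{C}^\bullet)=0.
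\]
By the Main Theorem, $\mathcal{D}_m$ is torsion, and it is zero for even $m$. All claims follow from the hypercohomology sequence.
\end{proof}

\section{Odd degrees}\label{sec_odd}

We prove Thm. \ref{thm_odd}. Let $\zeta$ be a root of unity of order $p$ if $p$ is odd, and of order $4$ if $p=2$. Put
\[
f:=(1-T)^p-\zeta+S^{p-1}T+S^p,\qquad A:=\bigl(\Z[\zeta][S,T]/(f)\bigr)_{\mathfrak{m}},
\]
where $\mathfrak{m}=(1-\zeta,S,T)$. We have $f\equiv 1-\zeta$ modulo $\mathfrak{m}^2$, so $A$ is regular with parameters $S,T$. It is flat over $\Z$, and it is the local ring of an arithmetic surface at a point $x$ with $\kappa(x)=\F_p$. We keep the notation $F$ and $R$. Two curves through $x$ matter.
\begin{itemize}
\item The horizontal curve $y_0$ is given by $S=0$. On it, $\omega:=1-T$ satisfies $\omega^p=\zeta$. So $A/(S)$ is the discrete valuation ring $\Z[\omega]_{(1-\omega)}$, and $\partial^{y_0}_x(1-\omega)=1$.
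\item The only vertical curve $y_1$ is given by $T^p-S^{p-1}T-S^p=0$ over $\F_p$. Its function field contains the root $T/S$ of $Z^p-Z-1$, and hence contains $\F_{p^p}$. Every branch of $y_1$ at $x$ thus has residue degree divisible by $p$. So $\partial^{y_1}_x\colon\kappa(y_1)^\times\to\Z$ takes values in $p\Z$.
\end{itemize}
The Gersten complex for $K_2$ is a complex, so the second point gives
\begin{equation}\label{eq_recip}
\sum\nolimits_{y\text{ horizontal}}\partial_x^y\partial_y\gamma\equiv 0\pmod p\qquad\text{for all }\gamma\in K_2(F).
\end{equation}

Let $n=2i-1\geq 3$. The field $\Q(\zeta)$ has $\cd_p=2$ and contains $\mu_p$. By \eqref{eq_ss}, there is a class $b\in K_{2i-2}(\Q(\zeta);\Z/p)$ which maps to a generator of $H^0(\Q(\zeta),\Z/p(i-1))$. We need three facts.
\begin{enumerate}
\item[(a)] \emph{For horizontal $y$, multiplication by $b$ is an isomorphism $\kappa(y)^\times/p\to K_n(\kappa(y);\Z/p)$.} Indeed, $\cd_p\kappa(y)\leq 2$, so the target is $H^1(\kappa(y),\Z/p(i))$.

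\item[(b)] \emph{The image of $K_{n+1}(F)$ in $K_{n+1}(F;\Z/p)$ lies in $K_2(F)\cdot b$.} Since $K_{n+1}(\overline{F})$ is divisible \cite{Su}, this image dies in $K_{n+1}(\overline{F};\Z/p)$. As $\cd_pF\leq 3$, it lies in the piece $H^2(F,\Z/p(i+1))$ of \eqref{eq_ss}. By Merkurjev--Suslin \cite{MS}, that piece is generated by the classes $\{u,v\}\cdot b$.

\item[(c)] \emph{There is $\xi\in K_n(\Z[\omega])$ with image $(1-\omega)\cdot b$ in $K_n(\Q(\omega);\Z/p)$.} The elements $1-\zeta_{p^r}$ are norm-compatible in the cyclotomic tower over $\Q(\omega)$. Following Soul\'e \cite{So}, the corestrictions of $(1-\zeta_{p^r})\otimes\zeta_{p^r}^{\otimes(i-1)}$ define a class in $H^1(\Z[\omega,1/p],\Z_p(i))$. By the projection formula, its reduction modulo $p$ is $(1-\omega)\otimes\zeta_p^{\otimes(i-1)}$. Finally, $K_n(\Z[\omega])\otimes\Z_p$ maps onto this cohomology group \cite[Thm. 8.7]{DF}; note that $\sqrt{-1}\in\Q(\omega)$ if $p=2$.
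\end{enumerate}

Push $\xi$ forward from $A/(S)$ to $A$. The result lies in $D_n(A)$. Suppose it is zero. By localization for $R$, there is then $\alpha\in K_{n+1}(F)$ with $\partial_{y_0}\alpha=\xi$, and with $\partial_y\alpha=0$ for all other horizontal $y$. By (b), the reduction of $\alpha$ is $\gamma\cdot b$ for some $\gamma\in K_2(F)$. Boundary maps commute with multiplication by $b$. So (a) and (c) show that, modulo $p$-th powers,
\[
\partial_{y_0}\gamma=1-\omega\qquad\text{and}\qquad\partial_y\gamma=1\quad\text{for the other horizontal }y.
\]
The sum in \eqref{eq_recip} is then $1$ modulo $p$, which is a contradiction.

The two properties of $y_0$ and $y_1$, and the bounds on cohomological dimension, are preserved by base change to $\Z_p$ and by henselization. So the same proof applies to those rings. \qed

\section{Appendix: Real places}\label{sec_appendix}

It remains to supply the statement used at the prime $2$ in Prop. \ref{prop_even}. The proof is the standard passage to totally positive cohomology.

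\begin{proposition}\label{prop_real}
Let $E$ be a number field, let $n\geq 2$ be even, and let $\eta\in K_n(E)\{2\}$. Suppose that $\eta$ maps to zero in $\pi_nKO$ under every real embedding of $E$. Then $\eta$ is the corestriction of an element of $K_n(E\otimes_\Q\Q(\sqrt{-1}))\{2\}$.
\end{proposition}

\begin{proof}
We may assume that $E':=E\otimes_\Q\Q(\sqrt{-1})$ is a field. Write $n=2j-2$ and $M:=\Q_2/\Z_2(j)$. Let $E_v$ run through the real closures of $E$, one for each real place. For a sheaf of spectra $\mathcal{F}$ on the \'etale site of $E$, put
\[
\mathcal{F}^+:=\operatorname{fib}\Bigl(\mathcal{F}(E)\longrightarrow\prod\nolimits_v\mathcal{F}(E_v)\Bigr).
\]
Define $H^s_+(E,-)$ for torsion Galois modules in the same way. By Tate's theorem, $H^s(E,-)\to\prod_vH^s(E_v,-)$ is bijective for $s\geq 3$ and surjective for $s=2$ \cite[I.4.10, I.4.16]{Mi}. Hence $H^s_+=0$ for $s\geq 3$.

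Let $\mathcal{F}$ be periodic \'etale $K$-theory with $\Q_2/\Z_2$-coefficients, and let $\mathcal{F}':=\mathcal{F}(-\otimes_EE')$. Let $\mathcal{G}$ be the fibre of $\cor\colon\mathcal{F}'\to\mathcal{F}$. On homotopy sheaves, $\cor$ is the trace map from an induced module. So the homotopy sheaves of $\mathcal{G}$ are those of $\mathcal{F}$, twisted by the quadratic character $\chi$ of $E'/E$. Prop. \ref{prop_descent} gives a spectral sequence
\[
H^s_+(E,\pi_t\mathcal{G})\Longrightarrow\pi_{t-s}\mathcal{G}^+,
\]
first with finite coefficients and then in the colimit, since only $s\leq 2$ occurs.

Lift $\eta$ to $K_{n+1}(E;\Q_2/\Z_2)=\pi_{n+1}\mathcal{F}(E)$. By Suslin \cite{Su}, $\pi_{n+1}\mathcal{F}(E_v)=\pi_{n+1}(KO;\Q_2/\Z_2)$. This group injects into $\pi_nKO$, because $\pi_{n+1}KO$ is finite. So our lift vanishes over each $E_v$, and comes from $\pi_{n+1}\mathcal{F}^+$. The obstruction to lifting it further to $\pi_{n+1}(\mathcal{F}')^+$ lies in $\pi_n\mathcal{G}^+$. It has components with $s=0$ and $s=2$.

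The first is detected over $\overline{E}$, where it vanishes because $\pi_{n+1}\mathcal{F}(\overline{E})=0$. The second lies in $H^2_+(E,M\otimes\chi)$. The module $M\otimes\chi$ is a quotient of the module $\operatorname{Ind}M$ induced from $E'$. Since $H^3_+=0$, this group is a quotient of
\[
H^2_+(E,\operatorname{Ind}M)=H^2(E',M),
\]
which is zero by Lemma \ref{lem_H2}. So the lift of $\eta$ is a corestriction from $K_{n+1}(E';\Q_2/\Z_2)$. Applying the Bockstein map finishes the proof.
\end{proof}

\end{document}
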